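\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\ve}{\varepsilon}
\newcommand{\Ex}{\mathbb{E}}
\def\Pr{\mathbb{P}}
\newcommand{\er}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{\bf On the decomposition of Bernoulli processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of the Bednorz--Lata{\l}a theorem (the former Bernoulli Conjecture), with the
constant $6$. The decomposition of the index set is found by minimizing one convex function. Apart from
basic probability and compactness, the only result used without proof is Pr\'ekopa's theorem on
log-concave functions.
\end{abstract}

\section{Introduction and Notation}

A central task in the theory of stochastic processes is to read the size of a supremum from the geometry
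of the index set, see the monographs \cite{LT,Tab}. The two basic examples are the following. Let $I$ be
a countable set, $(g_i)_{i\in I}$ independent standard normal r.v's and $(\ve_i)_{i\in I}$ independent
symmetric random signs. For a nonempty set $T\subset\ell^2(I)$ put
\[
g(T):=\Ex\sup_{t\in T}\sum_{i\in I}t_ig_i,\qquad b(T):=\Ex\sup_{t\in T}\sum_{i\in I}t_i\ve_i .
\]
If $T$ is infinite, these quantities are defined as the suprema of their values on finite subsets of $T$.

The Gaussian case was settled by Fernique \cite{Fe} and Talagrand \cite{Ta_reg}, whose majorizing
measure theorem identifies $g(T)$, up to universal factors, with the chaining functional $\gamma_2(T)$.
For Bernoulli processes there are two elementary bounds, $b(T)\leq\sup_{t\in T}\|t\|_1$ and
$b(T)\leq\sqrt{\pi/2}\,g(T)$. Together they give
\[
b(T)\leq\sup_{t\in T_1}\|t\|_1+\sqrt{\frac{\pi}{2}}\,g(T_2)\quad\mbox{whenever }T\subset T_1+T_2 .
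\]
Talagrand's Bernoulli Conjecture stated that for a suitable choice of $T_1$ and $T_2$ this bound has
the right order. It was proved by Bednorz and Lata{\l}a \cite[Theorem 1.1]{BL}. We give a new proof of
their theorem, which also provides a small explicit constant.

\begin{thm}
\label{th:main}
Let $T\subset\ell^2(I)$ satisfy $b(T)<\infty$. Then there are sets $T_1,T_2\subset\ell^2(I)$ such that
$T\subset T_1+T_2$,
\[
\sup_{t\in T_1}\|t\|_1\leq 6b(T)\quad\mbox{and}\quad g(T_2)\leq 6b(T).
\]
\end{thm}

The theorem is often stated with $\gamma_2(T_2)$ in place of $g(T_2)$. Up to constants the two forms
are equivalent by the majorizing measure theorem.

Let us recall the earlier proofs. The argument in \cite{BL} builds a sequence of partitions of $T$. It
rests on concentration and Sudakov minoration for Bernoulli processes, on Talagrand's chopping maps
(cf.\ \cite{TaGAFA}) and on a principle for removing coordinates that goes back to \cite{La}. Bednorz,
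Martynek and Meller \cite{BMM} shortened the construction of the partitions, keeping the Bernoulli
estimates, the removal principle and the partition criterion of \cite{BL}. Liu and Zadik \cite{LZ} found
an information-theoretic proof. They bound $b(T)$ from below by an integrated Bayes risk in a Cauchy
channel, pass to a rate--distortion integral through a new information--estimation inequality, and turn
this integral into a decomposition by a multiscale construction and a minimax argument. Their method
also gives a version of the theorem for a prescribed law of the index, which we do not consider. They
mention an independent proof generated by a model at OpenAI; we have not seen its text and make no
comparison with it. For recent work on variables with log-concave tails see \cite{HWW}.

The proof below needs no partitions, no truncated distances and no lower estimate specific to random
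signs other than Jensen's inequality. We truncate the Gaussian variables once, at a fixed level, and
leave the index set as it is. Here is an outline. Let $T\subset\er^n$ be finite and
$G=(g_1,\ldots,g_n)$. We choose vectors $a=(a_t)_{t\in T}$ in $\er^n$ so as to minimize
\begin{equation}
\label{eq:Phi}
\Phi(a):=\Ex\max_{t\in T}\big(\|a_t\|_1+\ip{t-a_t}{G}\big).
\end{equation}
This one quantity controls both parts of the decomposition $t=a_t+(t-a_t)$. Indeed, by keeping a single
term of the maximum, or by dropping the norms, we get
\begin{equation}
\label{eq:both}
\max_{t\in T}\|a_t\|_1\leq\Phi(a)\quad\mbox{and}\quad g(\{t-a_t\colon\ t\in T\})\leq\Phi(a).
\end{equation}
Let $X$ be the index at which the maximum in \eqref{eq:Phi} is attained. (In the actual proof we smooth
the maximum to avoid ties.) The first order conditions at the minimizer say that
\[
\|\Ex(G|X)\|_\infty\leq1\quad\mbox{and}\quad\Phi(a)=\Ex\ip{X}{G}.
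\]
The event $\{X=t\}$ is a convex constraint on $G$, so given $X$ each $g_i$ is concentrated around its
conditional mean, which lies in $[-1,1]$. Now write $G=(G-h(G))+h(G)$, where the first term is $G$
clipped coordinatewise to $[-5,5]$. This term contributes at most $5b(T)$ to $\Ex\ip{X}{G}$. The second
term contributes $\Ex\ip{X}{W}$ with $W=\Ex(h(G)|X)$. The vector $h(G)$ itself is neither bounded nor
subgaussian with a small constant, but its conditional expectation $W$ is both tiny in $\ell^\infty$ and
subgaussian with a small constant. This is the key point (Proposition \ref{prop:tail}). These two
properties match the two bounds in \eqref{eq:both} and give $\Ex\ip{X}{W}\leq\Phi(a)/6$. Hence
$\Phi(a)\leq5b(T)+\Phi(a)/6$, as required.

Several ingredients come from elsewhere. To use the subgaussian property of $W$ we need Talagrand's
comparison theorem for subgaussian vectors \cite{Ta_reg}. To keep the paper self-contained we include a
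one-page proof of it. Its first step is a discrete form of the area identity of Zadik \cite{Za} and of
Pathak and Zhivotovskiy \cite{PZ}, and its second step is chaining with relative entropy in the spirit of
\cite{AAV,Liu}. The idea that an entropy-optimal coupling with a Gaussian vector has strongly
log-concave conditional laws appears in the solution of Talagrand's convexity problem by Hua, Song and
Tudose \cite{HST}. Truncation is a classical way of comparing Gaussian and Bernoulli averages in spaces of
finite cotype, cf.\ \cite[Chapter 9]{LT}. What we believe to be new is Proposition \ref{prop:tail} and
its use at the minimizer of \eqref{eq:Phi}.

\medskip

In Section \ref{sec:est} we prove three known estimates and then Proposition \ref{prop:tail}. Section
\ref{sec:dec} treats finite subsets of $\er^n$, and Section \ref{sec:proof} deduces Theorem
\ref{th:main} by compactness. Section \ref{sec:quest} mentions what the method leaves open.

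\medskip

\noindent{\bf Notation.} We write $G=(g_1,\ldots,g_n)$ for a standard Gaussian vector in $\er^n$,
$\varphi$ for its density, and $x_+:=\max\{x,0\}$. A random vector $W$ in $\er^n$ is
\emph{$\sigma$-subgaussian} if
\[
\Ex e^{\ip{\theta}{W}}\leq e^{\sigma^2\|\theta\|_2^2/2}\quad\mbox{for all }\theta\in\er^n .
\]
Such a vector has mean zero and finite moments of all orders. Index sets are always nonempty.

\section{Estimates for Gaussian and Subgaussian Vectors}
\label{sec:est}

We begin with the simplest form of the contraction principle.

\begin{lem}
\label{lem:contr}
If $\xi=(\xi_1,\ldots,\xi_n)$ has independent mean zero coordinates with values in $[-K,K]$, $K>0$,
then $\Ex\max_{t\in T}\ip{t}{\xi}\leq Kb(T)$ for every finite $T\subset\er^n$.
\end{lem}

\begin{proof}
Given $\xi$, let $\ve_1,\ldots,\ve_n$ be independent signs with means $\xi_i/K$. For every
$\eta\in\{-1,1\}^n$ we have $\Pr(\ve=\eta)=\Ex\prod_i\frac12(1+\eta_i\xi_i/K)=2^{-n}$. Since
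$\xi=K\Ex(\ve|\xi)$, the claim follows from Jensen's inequality.
\end{proof}

Next comes Talagrand's comparison theorem \cite{Ta_reg} (see \cite{vH,ST} for its convex order form).
The reader who knows it may skip the proof: any universal constant in place of $20$ would do, at the
price of a higher truncation level below and a larger constant in Theorem \ref{th:main}.

\begin{thm}
\label{th:comp}
If $W$ is $\sigma$-subgaussian, $\sigma>0$, and $S\subset\er^n$ is finite, then
\[
\Ex\max_{u\in S}\ip{u}{W}\leq20\sigma g(S).
\]
\end{thm}

\begin{proof}
We may assume that $\sigma=1$. Let $U\in S$ be a point at which the maximum is attained, chosen as a
measurable function of $W$. Let $G_1,G_2,\ldots$ be independent copies of $G$, independent of $W$. Fix
$s_0>0$ and for $k\geq1$ put
\[
s_k:=2^ks_0,\qquad Y_k:=s_kU+G_k,\qquad V_k:=v_k(Y_k),
\]
where $v_k(y)$ is the point of $S$ nearest to $y/s_k$, ties being broken by a fixed ordering of $S$. Let
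$V_0$ be a fixed point of $S$, and set $d_k:=\Ex\|V_k-U\|_2^2$ for $k\geq0$.

\emph{Step 1. The errors $d_k$ are controlled by $g(S)$.} Define
\[
f(s):=\Ex\max_{u\in S}\Big(\ip{u}{G_1}-\frac s2\|u-U\|_2^2\Big),\quad s>0 .
\]
Then $f(s)\leq g(S)$, and the choice $u=U$ shows that $f(s)\geq0$. We may replace $G_1$ by any $G_k$ in
this definition. For $k\geq1$ the point $V_k$ maximizes $\ip{u}{G_k}-\frac{s_k}{2}\|u-U\|_2^2$ over $S$,
so
\[
f(s_{k-1})\geq\Ex\Big(\ip{V_k}{G_k}-\frac{s_{k-1}}{2}\|V_k-U\|_2^2\Big)=f(s_k)+\frac14s_kd_k .
\]
Summing over $k\geq1$ we obtain
\begin{equation}
\label{eq:area}
D:=\sum_{k\geq0}s_kd_k\leq4g(S)+s_0\,\mathrm{diam}(S)^2 .
\end{equation}

\emph{Step 2. One link of the chain.} Fix $k\geq1$ and let $Y:=(Y_1,\ldots,Y_k)$. The vector
$s_k(V_k-V_{k-1})$ is a bounded function of $Y$, which we denote by $\theta(Y)$. For
$y=(y_1,\ldots,y_k)\in(\er^n)^k$ put
\[
q_W(y):=\prod_{j=1}^k\varphi(y_j-s_jU),\qquad
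q(y):=\varphi(y_1-s_1V_0)\prod_{j=2}^k\varphi\big(y_j-s_jv_{j-1}(y_{j-1})\big).
\]
Then $q_W$ is the conditional density of $Y$ given $W$. The function $q$ is a nonrandom probability
density, as one sees by integrating out $y_k,\ldots,y_1$ in this order. Since $W$ is $1$-subgaussian,
\[
\Ex\Big(\frac{q(Y)}{q_W(Y)}\,e^{\ip{\theta(Y)}{W}-\|\theta(Y)\|_2^2/2}\Big)
=\int q(y)\,\Ex e^{\ip{\theta(y)}{W}-\|\theta(y)\|_2^2/2}\,dy\leq1,
\]
and Jensen's inequality gives
\begin{equation}
\label{eq:jensen}
\Ex\ip{\theta(Y)}{W}\leq\frac12\Ex\|\theta(Y)\|_2^2+\Ex\log\frac{q_W(Y)}{q(Y)} .
\end{equation}
The first term on the right is at most $s_k^2(d_k+d_{k-1})$. As $G_j$ is independent of $(U,V_{j-1})$,
the second one equals
\[
\frac12\sum_{j=1}^k\Ex\Big(\|G_j+s_j(U-V_{j-1})\|_2^2-\|G_j\|_2^2\Big)
=\frac12\sum_{j=1}^ks_j^2d_{j-1}=2\sum_{j=0}^{k-1}s_j^2d_j .
\]
Dividing \eqref{eq:jensen} by $s_k$ we get
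\[
\Ex\ip{V_k-V_{k-1}}{W}\leq s_kd_k+2s_{k-1}d_{k-1}+2\sum_{j=0}^{k-1}2^{j-k}s_jd_j .
\]

We add these inequalities for $k=1,\ldots,m$. Since $\Ex\ip{V_0}{W}=0$, the result is
$\Ex\ip{V_m}{W}\leq5D$. By \eqref{eq:area} we have $d_m\to0$, so the Cauchy--Schwarz inequality yields
$\Ex\ip{U}{W}\leq5D$. It remains to use \eqref{eq:area} and let $s_0\to0$.
\end{proof}

Pr\'ekopa's theorem \cite{Pr} states that if $F\colon\er^n\times\er^n\to[0,\infty)$ is log-concave, then
so is $\theta\mapsto\int F(\theta,x)\,dx$. It has the following standard consequence.

\begin{lem}
\label{lem:prekopa}
Let $p\colon\er^n\to(0,1]$ be log-concave and let $Y$ have a density proportional to $p\varphi$. Then
\[
\Ex e^{\ip{\theta}{Y}}\leq e^{\ip{\theta}{\Ex Y}+\|\theta\|_2^2/2}\quad\mbox{for all }\theta\in\er^n .
\]
\end{lem}

\begin{proof}
The smooth function
\[
\psi(\theta):=\log\Ex e^{\ip{\theta}{Y}}-\frac12\|\theta\|_2^2
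=\log\int p(x)\varphi(x-\theta)\,dx-\log\int p(x)\varphi(x)\,dx
\]
is concave by Pr\'ekopa's theorem. Hence
$\psi(\theta)\leq\psi(0)+\ip{\theta}{\nabla\psi(0)}=\ip{\theta}{\Ex Y}$.
\end{proof}

We now come to the main estimate. Define
\[
h(x):=(x-5)_+-(-x-5)_+,\qquad h(G):=(h(g_1),\ldots,h(g_n)),
\]
so that $h$ is odd and $|x-h(x)|\leq5$. We also fix the constants
\[
\sigma_0:=\frac{1}{125},\qquad\delta:=\frac{\sigma_0^2}{2}=\frac{1}{31250},
\]
which satisfy
\begin{equation}
\label{eq:const}
\frac14e^{-9}\leq\delta\quad\mbox{and}\quad\delta+20\sigma_0\leq\frac16 .
\end{equation}

\begin{prop}
\label{prop:tail}
Let $X$ be a r.v.\ with values in a finite set $T$ such that $\Pr(X=t|G)=p_t(G)$, where each
$p_t\colon\er^n\to(0,1]$ is log-concave. Suppose that $\|\Ex(G|X)\|_\infty\leq1$. Then the vector
$W:=\Ex(h(G)|X)$ satisfies $\|W\|_\infty\leq\delta$ and is $\sigma_0$-subgaussian.
\end{prop}

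\begin{proof}
Given $X=t$, the vector $G$ has a density proportional to $p_t\varphi$. Lemma \ref{lem:prekopa} thus
gives $\Ex(e^{\pm4g_i}|X)\leq e^{4+8}$. From $y_+\leq e^{y-1}$ we get
$(x-5)_+\leq\frac14e^{4x-21}$, and therefore
\[
0\leq\Ex\big((\pm g_i-5)_+\big|X\big)\leq\frac14e^{-9}\leq\delta .
\]
The coordinate $W_i$ is the difference of these two conditional expectations, so $|W_i|\leq\delta$.

To prove the second assertion, first note that
\[
\Ex\cosh h(g_1)-1=\sqrt{\frac2\pi}\int_0^\infty(\cosh u-1)e^{-(u+5)^2/2}\,du
\leq e^{-25/2}\int_0^\infty e^{-4u}\,du\leq\delta .
\]
The variable $h(g_1)$ is symmetric, and $\cosh(\lambda x)-1\leq\lambda^2(\cosh x-1)$ for
$|\lambda|\leq1$. Hence
\begin{equation}
\label{eq:mgf}
\Ex e^{\lambda h(g_1)}=\Ex\cosh(\lambda h(g_1))\leq1+\delta\lambda^2\leq e^{\delta\lambda^2}
\quad\mbox{for }|\lambda|\leq1 .
\end{equation}
Fix $\theta\in\er^n$ and let $J:=\{i\colon\ |\theta_i|\leq1\}$. For the coordinates outside $J$ we use
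the uniform bound on $W$:
\[
\sum_{i\notin J}\theta_iW_i\leq\delta\sum_{i\notin J}|\theta_i|\leq\delta\sum_{i\notin J}\theta_i^2 .
\]
For the coordinates in $J$ we use the conditional Jensen inequality, the independence of the $g_i$ and
\eqref{eq:mgf}:
\[
\Ex\exp\Big(\sum_{i\in J}\theta_iW_i\Big)\leq\Ex\exp\Big(\sum_{i\in J}\theta_ih(g_i)\Big)
\leq\exp\Big(\delta\sum_{i\in J}\theta_i^2\Big).
\]
Together these bounds give
$\Ex e^{\ip{\theta}{W}}\leq e^{\delta\|\theta\|_2^2}=e^{\sigma_0^2\|\theta\|_2^2/2}$.
\end{proof}

\section{Decomposition of Finite Sets}
\label{sec:dec}

In this section $T$ is a finite subset of $\er^n$ and $\Phi$ is given by \eqref{eq:Phi}. The following
lemma records the first order conditions for a smoothed version of $\Phi$.

\begin{lem}
\label{lem:min}
For every $\tau>0$ there exist $a\in(\er^n)^T$ and a $T$-valued r.v.\ $X$, defined jointly with $G$,
such that $X$ satisfies the assumptions of Proposition \ref{prop:tail} and
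\begin{equation}
\label{eq:value}
\Phi(a)\leq\Ex\ip{X}{G}+\tau\log|T| .
\end{equation}
\end{lem}

\begin{proof}
Let
\[
H_t(a,x):=\|a_t\|_1+\ip{t-a_t}{x},\qquad\Phi_\tau(a):=\tau\,\Ex\log\sum_{t\in T}e^{H_t(a,G)/\tau}.
\]
The function $\Phi_\tau$ is continuous and $\Phi_\tau(a)\geq\Phi(a)\geq\max_t\|a_t\|_1$, so it attains
its minimum at some point $a$. Set
\[
p_t(x):=\frac{e^{H_t(a,x)/\tau}}{\sum_{s\in T}e^{H_s(a,x)/\tau}}
\]
and choose $X$ with $\Pr(X=t|G)=p_t(G)$. Each $p_t$ is positive and log-concave, because $H_s(a,x)$ is
affine in $x$ and the logarithm of a sum of exponentials of affine functions is convex.

Let $z_t:=\Ex(G|X=t)$. Fix $t\in T$ and $v\in\er^n$, and let $N(v)$ be the right derivative of
$r\mapsto\|a_t+rv\|_1$ at $r=0$. We replace $a_t$ by $a_t+rv$, keep the other vectors fixed, and take
the right derivative of $\Phi_\tau$ at $r=0$. We may differentiate under the expectation, since the
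difference quotients are bounded by $\|v\|_1+|\ip{v}{G}|$. By minimality of $a$,
\[
0\leq\Ex\big[p_t(G)\big(N(v)-\ip{v}{G}\big)\big]=\Pr(X=t)\big(N(v)-\ip{v}{z_t}\big).
\]
Thus $\ip{v}{z_t}\leq N(v)$ for all $v$. As $N(v)\leq\|v\|_1$ and $N(-a_t)=-\|a_t\|_1$, it follows that
\begin{equation}
\label{eq:foc}
\|z_t\|_\infty\leq1\quad\mbox{and}\quad\|a_t\|_1\leq\ip{a_t}{z_t}.
\end{equation}
In particular $X$ satisfies the assumptions of Proposition \ref{prop:tail}.

For every $t\in T$ we have $\tau\log\sum_se^{H_s(a,x)/\tau}=H_t(a,x)+\tau\log(1/p_t(x))$. We average
this identity with the weights $p_t(x)$, use the bound $\sum_tp_t\log(1/p_t)\leq\log|T|$, put $x=G$ and
take expectations. This gives
\begin{align*}
\Phi(a)\leq\Phi_\tau(a)&\leq\Ex H_X(a,G)+\tau\log|T|
\\
&=\Ex\ip{X}{G}+\Ex\big(\|a_X\|_1-\ip{a_X}{z_X}\big)+\tau\log|T|,
\end{align*}
and \eqref{eq:value} follows from the second inequality in \eqref{eq:foc}.
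\end{proof}

\begin{prop}
\label{prop:finite}
There exists $a\in(\er^n)^T$ such that $\Phi(a)\leq6b(T)$.
\end{prop}

\begin{proof}
Fix $\tau>0$, take $a$ and $X$ from Lemma \ref{lem:min} and let $W:=\Ex(h(G)|X)$. Since
$\Ex\ip{X}{h(G)}=\Ex\ip{X}{W}$, we have
\[
\Ex\ip{X}{G}=\Ex\ip{X}{G-h(G)}+\Ex\ip{a_X}{W}+\Ex\ip{X-a_X}{W}.
\]
The coordinates of $G-h(G)$ are independent, symmetric and bounded by $5$, so by Lemma \ref{lem:contr}
\[
\Ex\ip{X}{G-h(G)}\leq\Ex\max_{t\in T}\ip{t}{G-h(G)}\leq5b(T).
\]
Proposition \ref{prop:tail}, Theorem \ref{th:comp} and \eqref{eq:both} give
\begin{align*}
\Ex\ip{a_X}{W}&\leq\delta\max_{t\in T}\|a_t\|_1\leq\delta\,\Phi(a),
\\
\Ex\ip{X-a_X}{W}&\leq\Ex\max_{t\in T}\ip{t-a_t}{W}\leq20\sigma_0\,g(\{t-a_t\colon\ t\in T\})
\leq20\sigma_0\Phi(a).
\end{align*}
Therefore, by \eqref{eq:value} and \eqref{eq:const},
\[
\Phi(a)\leq5b(T)+\frac16\Phi(a)+\tau\log|T| .
\]
Thus $\inf\Phi\leq6b(T)+\frac65\tau\log|T|$ for every $\tau>0$, that is, $\inf\Phi\leq6b(T)$. The
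infimum is attained because $\Phi$ is continuous and $\Phi(a)\geq\max_t\|a_t\|_1$.
\end{proof}

\section{Proof of the Main Result}
\label{sec:proof}

For finite $T$ and $I$, Theorem \ref{th:main} is just Proposition \ref{prop:finite} combined with
\eqref{eq:both}. The general case follows by compactness.

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $M:=6b(T)$ and $B:=\{x\in\er^I\colon\ \|x\|_1\leq M\}$. In the topology of coordinatewise
convergence $B$ is a closed subset of $[-M,M]^I$, so $B^T$ is compact by Tychonoff's theorem. For
nonempty finite sets $F\subset T$ and $J\subset I$ define
\[
C(F,J):=\Big\{a\in B^T\colon\ \Ex\max_{t\in F}\sum_{i\in J}(t_i-a_{t,i})g_i\leq M\Big\}.
\]
This set is closed, as the expectation is a continuous function of finitely many coordinates of $a$.

It is also nonempty. Indeed, let $t_J:=(t_i)_{i\in J}$ and $F_J:=\{t_J\colon\ t\in F\}$. Jensen's
inequality gives $b(F_J)\leq b(F)\leq b(T)$. We apply Proposition \ref{prop:finite} to $F_J$. For
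$t\in F$ we let $a_t$ be the vector assigned to $t_J$, extended by zero outside $J$, and for
$t\notin F$ we put $a_t:=0$. Then $a\in C(F,J)$ by \eqref{eq:both}.

If $F\subset F'$ and $J\subset J'$, then $C(F',J')\subset C(F,J)$, again by Jensen's inequality. So the
sets $C(F,J)$ have the finite intersection property, and some $a\in B^T$ belongs to all of them. Put
\[
T_1:=\{a_t\colon\ t\in T\},\qquad T_2:=\{t-a_t\colon\ t\in T\}.
\]
Then $T_1,T_2\subset\ell^2(I)$, $T\subset T_1+T_2$ and $\sup_{t\in T_1}\|t\|_1\leq M$. Finally, fix a
finite set $F\subset T$ and let $J$ increase to $I$. The sums $\sum_{i\in J}(t_i-a_{t,i})g_i$ converge in
$L^2$ for each $t\in F$, so $g(\{t-a_t\colon\ t\in F\})\leq M$. Hence $g(T_2)\leq M$.
\end{proof}

\section{Further Questions}
\label{sec:quest}

We have not tried to optimize the truncation or the constant in Theorem \ref{th:comp}, and we do not
know the best constant in Theorem \ref{th:main}.

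The only argument above that involves more than one scale is the proof of Theorem \ref{th:comp}. That
theorem is applied just once, to the special vector $\Ex(h(G)|X)$. Can this case be handled without any
chaining?

Finally, nothing in the construction makes $a_t$ depend linearly on $t$. So it gives no information on
the problem of Kwapie\'n stated in the introduction of \cite{BL}, which asks for a decomposition of the
coefficients of a vector-valued Bernoulli series.

\end{document}
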